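\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\be}{\mathbf e}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\length}{\lambda}
\newcommand{\sy}{\rightsquigarrow}
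\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Powers of a nodal cubic]{Hilbert-Kunz functions of the powers of a nodal cubic: a proof of Monsky's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f=x^3+y^3+xyz$ in characteristic $2$ and let $q$ run through the powers of $2$. We determine the colength of $(x^q,y^q,z^q,f^c)$ for all $q$ and $c$. This proves a conjecture published by Monsky in 2008. The proof uses a two-step filtration of the syzygy bundle on the curve $f=0$, of a kind that is preserved both by Frobenius pullback and by taking syzygies. It follows that the hypersurface $uv+x^3+y^3+xyz$ has Hilbert-Kunz multiplicity $\frac43+\frac{5}{14\sqrt7}$ and $F$-signature $\frac23-\frac{5}{14\sqrt7}$. We also prove that both invariants of the hypersurface $uv+f(x,y,z)+f(x',y',z')$ over $\mathbb F_2$ are transcendental.
\end{abstract}

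\maketitle

\section{Introduction}

Let us start by fixing notation. The ground field is $k=\mathbb F_2$; none of the lengths below changes if $k$ is enlarged. We write $q$ for $2^n$, $\length(M)$ for the length of a module $M$, and $\D$ for the set of dyadic rationals in $[0,1]$. If $g\in k[x_1,\dots,x_r]$ is a nonzero polynomial without constant term, put
\[
\phi_g(c/q)=q^{-r}\length\big(k[x_1,\dots,x_r]/(x_1^q,\dots,x_r^q,g^c)\big),\qquad 0\le c\le q .
\]
Frobenius is flat on a polynomial ring, so $\phi_g$ is a well defined function on $\D$. The Hilbert-Kunz function of the hypersurface $g=0$ at the origin is $e_n(g)=q^r\phi_g(1/q)$. Its Hilbert-Kunz multiplicity $\ehk(g)$ is the limit of $e_n(g)/q^{r-1}$, see \cite{M1}. We denote its $F$-signature \cite{HL,Tu} by $s(g)$. Following \cite{MT1}, a function $\phi$ on $\D$ is a \emph{$2$-fractal} if the functions $t\mapsto\phi((t+c)/q)$, for all $q$ and $0\le c<q$, span a finite dimensional vector space.

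The subject of this paper is the function $\phi_f$ of the nodal cubic $f=x^3+y^3+xyz$. The functions $\phi_g$ matter because they determine the Hilbert-Kunz functions of sums of polynomials in disjoint sets of variables \cite{HM}. Monsky and Teixeira \cite{MT1,MT2} showed that $\phi_g$ is a $2$-fractal when $g$ has two variables, and derived many rationality results from this. In \cite{M2}, Monsky conjectured on the basis of computer calculations that $\phi_f$ obeys an explicit infinite system of functional equations (Conjecture~\ref{monsky} below). He showed that the conjecture implies
\[
\ehk(uv+x^3+y^3+xyz)=\frac43+\frac5{14\sqrt7},
\]
and he drew further conditional consequences in \cite{M3,M4}. Brenner \cite{B2} later proved by a different method that irrational Hilbert-Kunz multiplicities exist, but his construction does not bear on this example. The values $\phi_f(1/q)$ are known from work of Pardue (see \cite{BC,M5}). To our knowledge the conjecture itself has remained open, and the above multiplicity is still recorded as conjectural in the 2026 paper \cite{Me}. We prove the conjecture here.

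Our starting point is the method by which Li \cite[Sections 2 and 3]{L} studies the socle degrees of the Frobenius powers of $(x^d,y^d,z^d)$ on a smooth plane curve. One reads the graded pieces of the quotients from the cohomology of the syzygy bundle, and controls that cohomology by a filtration compatible with Frobenius. This method goes back to Brenner \cite{B1} and Trivedi \cite{Tr}. Monsky \cite{M5} applied it to the reduced nodal cubic, using results of Burban \cite{Bu}. The difficulty with $\phi_f$ is that it involves the nonreduced curves $f^c=0$. We avoid them by working with a filtration that is compatible with syzygies as well as with Frobenius.

The paper is arranged as follows. In Section~\ref{rules} we state the conjecture and the main result, Theorem~\ref{main}, which covers all the ideals $(x^d,y^d,z^d)$. We then attach a function $\Phi_\E$ on $\D$ to every vector bundle $\E$ on the cubic. Frobenius pullback magnifies the left half of this function, and passing to a syzygy reflects it. In Section~\ref{bundles} we describe a family of bundles that is closed under these two operations, and we deduce Theorem~\ref{main}.

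In Section~\ref{applications} we compute the Hilbert-Kunz series, the Hilbert-Kunz multiplicity and the $F$-signature of $uv+f$ (Theorem~\ref{irrational}). We also give an explicit polynomial with seven terms whose Hilbert-Kunz multiplicity and $F$-signature are transcendental (Theorem~\ref{transcendental}). The transcendence statement needed for this is proved in Section~\ref{integral}.

\section{Behavior of colengths under syzygies and Frobenius}\label{rules}

From now on $S=k[x,y,z]$, $f=x^3+y^3+xyz$, $R=S/(f)$, $\m=(x,y,z)R$ and $C=\operatorname{Proj}R$. We put $\epsilon(t)=t-t^2$. The following functions were introduced in \cite{M2}.

\begin{definition}\label{phim}
The functions $\varphi_m$ on $\D$, for $m\geq0$, are defined by $\varphi_m(0)=\varphi_m(1)=0$ and, inductively on the denominator, by
\begin{align*}
8\varphi_m\Big(\frac t2\Big)&=(4m+3)t+
\begin{cases}\varphi_{m+1}(t),& m\text{ even},\\ \varphi_{m-1}(t)+\epsilon(t),& m\text{ odd},\end{cases}\\
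8\varphi_m\Big(\frac{1+t}2\Big)&=(4m+3)(1-t)+
\begin{cases}\varphi_0(t),&m=0,\\ \varphi_{m-1}(t)+\epsilon(t),& m>0\text{ even},\\ \varphi_{m+1}(t),& m\text{ odd}.\end{cases}
\end{align*}
\end{definition}

\begin{conj}[Monsky]\label{monsky}
For all $t\in\D$, one has $\phi_f(t)=t+\varphi_0(t)$.
\end{conj}

This is the case $d=1$ of our main result.

\begin{theorem}\label{main}
Let $d\ge1$ and $I=(x^d,y^d,z^d)R$. For $0\le c\le q$ and $t=c/q$,
\[
\frac{\length\big(S/(x^{dq},y^{dq},z^{dq},f^c)\big)}{q^3}
=\length(R/I)\,t+\Big\lfloor\frac d3\Big\rfloor\epsilon(t)+
\begin{cases}\varphi_0(1-t),&d\equiv0 \bmod 3,\\ \varphi_0(t),&d\equiv1\bmod3,\\ \varphi_1(t),&d\equiv2\bmod3.\end{cases}
\]
In particular, Conjecture~\ref{monsky} holds.
\end{theorem}

The proof is completed in Section~\ref{bundles}. We prepare for it by extending the function $\phi_f(t)-t$ to modules that need not have finite length.

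Modules over $S$ and $R$ are finitely generated and graded, and $H_M(T)$ is the Hilbert series of $M$. We write $F^n(-)$ for base change along the $n$-th iterate of the Frobenius of $S$ (not of $R$), and $F=F^1$. This functor is exact. Applying it to a free resolution gives $H_{F(M)}(T)=(1+T)^3H_M(T^2)$.

Call an $R$-module $M$ \emph{admissible} if it is locally free away from $\m$. Modules of finite length are admissible, and so are syzygies of admissible modules. If $M$ is admissible, then $N=F^n(M)$ is killed by $f^q$. As a graded $k[f]$-module it is therefore a direct sum of shifts of the modules $k[f]/(f^i)$ with $1\le i\le q$. We call these summands \emph{blocks of size $i$}, and we let $b_i(N)$ be their number. Away from the origin $N$ is locally free over $S/(f^q)$. Hence $(0:_Nf)/f^{q-1}N$ has finite length. This length is $\sum_{i<q}b_i(N)$, so only finitely many blocks have size less than $q$.

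\begin{definition}\label{Phi}
For an admissible module $M$ and $0\le c\le q$, put
\[
\Phi_M(c/q)=q^{-3}\sum_{0<i<q}b_i(F^n(M))\,\kappa_q(i,c),\qquad
\kappa_q(i,c)=\min\{i,c\}-\frac{ic}q .
\]
\end{definition}

Working one block at a time, we see that for $N=F^n(M)$
\begin{equation}\label{series}
q^3\Phi_M(c/q)=\lim_{T\to1}\Big(H_{N/f^cN}(T)-\frac{1-T^{3c}}{1-T^{3q}}H_N(T)\Big);
\end{equation}
the blocks of size $q$ contribute zero to the expression in parentheses. If $(c,q)$ is replaced by $(2c,2q)$, this expression is evaluated at $T^2$ and multiplied by $(1+T)^3$. So $\Phi_M$ is a well defined function on $\D$. It vanishes at $0$ and $1$, and it does not change when the grading of $M$ is shifted.

Parts (2) and (3) of the next proposition are analogous to the reflection and magnification operators that Monsky and Teixeira \cite{MT1} use for ideals in two variables.

\begin{prop}\label{modules}
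Let $M$ be admissible and $t=c/q\in\D$.
\begin{itemize}
\item[(1)] If $\length(M)<\infty$, then $\Phi_M(t)=q^{-3}\length\big(F^n(M)/f^cF^n(M)\big)-\length(M)t$.
\item[(2)] If $0\to M'\to G\to M\to0$ is exact and $G$ is a free $R$-module, then $\Phi_{M'}(t)=\Phi_M(1-t)$.
\item[(3)] The module $\overline M=F(M)/fF(M)$ is admissible, and
\[8\Phi_M(t/2)=\Phi_{\overline M}(t)+8\Phi_M(1/2)\,t.\]
\end{itemize}
\end{prop}

\begin{proof}
(1) This follows from (\ref{series}), because $\length(F^n(M))=q^3\length(M)$.

(2) The sequence stays exact under $F^n$. The module $F^n(G)$ is free over $S/(f^q)$, hence over $k[f]/(f^q)$. Over the latter ring, a block of size $i$ has a block of size $q-i$ as its syzygy. By Schanuel's lemma, $b_{q-i}(F^n(M'))=b_i(F^n(M))$ for $0<i<q$. Now use $\kappa_q(q-i,c)=\kappa_q(i,q-c)$.

(3) The module $\overline M$ is the base change of $M$ along the Frobenius of $R$, so it is admissible. Put $N=F^{n+1}(M)$. Then $F^n(\overline M)=N/f^qN$, and a block of $N$ of size $i$ yields a block of $N/f^qN$ of size $\min\{i,q\}$. For $c\le q$ we have
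\[
\kappa_{2q}(i,c)=\kappa_q(\min\{i,q\},c)+\frac cq\,\kappa_{2q}(i,q),
\]
and all three terms vanish when $i=2q$. Sum over the blocks of $N$ and divide by $q^3$.
\end{proof}

For a torsion-free coherent sheaf $\G$ on $C$, the module $\Gamma_*(\G)=\bigoplus_iH^0(C,\G(i))$ is maximal Cohen-Macaulay over $R$. Conversely, every maximal Cohen-Macaulay $R$-module is recovered in this way from its sheaf. For a vector bundle $\E$ on $C$, we write $\Phi_\E$ and $H_\E$ for $\Phi_{\Gamma_*(\E)}$ and $H_{\Gamma_*(\E)}$. We denote by $F^*\E$ the pullback of $\E$ under the Frobenius morphism of $C$.

\begin{cor}\label{sheaves}
Let $\E$ be a vector bundle on $C$. Then
\begin{align}
8\Phi_\E(t/2)&=\Phi_{F^*\E}(t)+8\Phi_\E(1/2)\,t,\label{half}\\
8\Phi_\E(1/2)&=\lim_{T\to1}\Big(H_{F^*\E}(T)-\frac{(1+T)^3}{1+T^3}H_\E(T^2)\Big).\label{mid}
\end{align}
\end{cor}

\begin{proof}
The module $M=\Gamma_*(\E)$ has a free resolution $0\to G_1\to G_0\to M\to0$ over $S$. Tensoring with $R$ gives an exact sequence
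\begin{equation}\label{periodic}
0\to M(-3)\to G_1\otimes R\to G_0\otimes R\to M\to0 .
\end{equation}
The associated sheaves are vector bundles, so their sequence remains exact under $F^*$. As $\Gamma_*$ is left exact, we obtain the exact sequence
\[
0\to\Gamma_*(F^*\E)(-6)\to F(G_1)\otimes R\to F(G_0)\otimes R\to\overline M\to0 .
\]
Two applications of Proposition~\ref{modules}(2) give $\Phi_{\overline M}=\Phi_{F^*\E}$. So (\ref{half}) follows from Proposition~\ref{modules}(3). The same sequence gives $H_{\overline M}=(1-T^3)H_{F(M)}+T^6H_{F^*\E}$, whence
\[
H_{\overline M}-\frac{H_{F(M)}}{1+T^3}=T^6\Big(H_{F^*\E}-\frac{H_{F(M)}}{1+T^3}\Big).
\]
Thus (\ref{mid}) is the case $c=1$, $q=2$ of (\ref{series}).
\end{proof}

\section{Syzygy bundles on the nodal cubic}\label{bundles}

The curve $C$ is integral, and its only singular point is the node $(0:0:1)$. Its normalization $\mathbb P^1=\operatorname{Proj}k[\sigma,\tau]\to C$ is given by
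\[
x=\sigma^2\tau,\qquad y=\sigma\tau^2,\qquad z=\sigma^3+\tau^3 .
\]
By a dimension count, this identifies $R_i$ with the space of binary forms $g$ of degree $3i$ such that $g(1,0)=g(0,1)$. The dualizing sheaf of $C$ is $\cO=\cO_C$. So $\G\mapsto\G^\vee=\mathcal Hom(\G,\cO)$ is an exact duality on torsion-free sheaves, and $h^i(\G^\vee)=h^{1-i}(\G)$.

\medskip
\noindent{\bf Chains of lines.}
The sheaves we need are special cases of the string sheaves of Drozd and Greuel \cite{DG}; their classification theorem will not be used. For $r\ge1$, let $X_r$ be the chain of $r$ copies of $\mathbb P^1$ in which the point $(0:1)$ of the $i$-th copy is glued to the point $(1:0)$ of the next one. The normalization map on each copy defines a finite morphism $\pi\colon X_r\to C$. Its fibers are reduced. Indeed, $x/z$ and $y/z$ vanish to orders $1$ and $2$ at $(1:0)$ and to orders $2$ and $1$ at $(0:1)$, so they generate the maximal ideal at each point over the node.

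Let $\cL_\ell$ be the line bundle on $X_r$ of degree $\ell$ on every component. Its global sections are the sums $\sum_{i=1}^rg_i\be_i$, where $\be_i$ marks the $i$-th component and the $g_i$ are binary forms of degree $\ell$ with $g_i(0,1)=g_{i+1}(1,0)$. Define torsion-free sheaves of rank $r$ on $C$ by
\[
\V_{r,\ell}=\pi_*\cL_\ell,\qquad \W_{r,\ell}=(\V_{r,-\ell})^\vee .
\]
For either sheaf, twisting by $\cO(1)$ increases $\ell$ by $3$. We have $\chi(\V_{r,\ell})=r\ell+1$, and
\[
h^0(\V_{r,\ell})=\begin{cases}r\ell+1,&\ell\ge0,\\0,&\ell<0,\end{cases}
\qquad
h^0(\W_{r,\ell})=\begin{cases}r\ell-1,&\ell>0,\\0,&\ell\le0.\end{cases}
\]
Moreover $h^1(\W_{r,\ell})=0$ for $\ell>0$.

The following filtrations play for us the part that strong Harder-Narasimhan filtrations play in \cite{B1,L}.

\begin{definition}\label{type}
A vector bundle $\E$ on $C$ has \emph{type $(r;a,b)$} if there is an exact sequence
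\begin{equation}\label{filt}
0\to\W_{r,b}\to\E\to\V_{r,a}\to0
\end{equation}
that remains exact under $\Gamma_*$.
\end{definition}

When $a<b$, the last requirement is automatic. For each $i$ we then have $a+3i<0$ or $b+3i>0$, so one of $H^0(\V_{r,a}(i))$ and $H^1(\W_{r,b}(i))$ is zero.

\begin{lemma}\label{start}
Let $\cS$ be the kernel of $(x^d,y^d,z^d)\colon\cO(-d)^3\to\cO$. Then $\cS(2d)$ has type $(1;d,2d)$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the ideal sheaf generated by $x^d$ and $y^d$. It is the unit ideal away from the node. By the orders of vanishing noted above and Nakayama's lemma, at the node it consists of all functions on the normalization that vanish to order at least $d$ at both $(1:0)$ and $(0:1)$. So $\mathcal J\cong\V_{1,-2d}$. Since $z$ does not vanish at the node, the third projection maps $\cS$ onto $\mathcal J(-d)\cong\V_{1,-5d}$.

The bundle $\cS$ has rank two and determinant $\cO(-3d)$, so $\cS\cong\cS^\vee(-3d)$. Under this isomorphism $(\V_{1,-5d})^\vee(-3d)=\W_{1,-4d}$ is a subsheaf of $\cS$ that agrees generically with the kernel of the projection. Both subsheaves have torsion-free quotient, so they are equal. Hence $\cS$ has type $(1;-5d,-4d)$.
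\end{proof}

\begin{lemma}\label{frob}
Suppose $\E$ has type $(r;a,b)$, where $a<b$ or $a=b=0$. Then $F^*\E$ has type $(r;2a,2b)$.
\end{lemma}

\begin{proof}
Squaring sections defines a map $F^*\V_{r,\ell}\to\V_{r,2\ell}$, which we claim is surjective. Let $A$ be the local ring of a closed point of $C$, and let $B$ be the stalk of $\pi_*\cO_{X_r}$ there. Trivialize $\cL_\ell$ over the semilocal ring $B$. The image of the map is then the $A$-submodule of $B$ generated by the squares. The fiber ring $B/\m_AB$ is a product of finite fields, so all its elements are squares. The claim follows by Nakayama's lemma. Comparing ranks, we also see that the map is an isomorphism over the smooth locus of $C$.

The surjections $\E\to\V_{r,a}$ and $\E^\vee\to\V_{r,-b}$ therefore induce surjections $F^*\E\to\V_{r,2a}$ and $(F^*\E)^\vee\to\V_{r,-2b}$. The dual of the second one is an injection $\W_{r,2b}\to F^*\E$ with torsion-free cokernel. Over the smooth locus, the sequence
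\[
0\to\W_{r,2b}\to F^*\E\to\V_{r,2a}\to0
\]
is the pullback of (\ref{filt}), so it is exact there. The image of the first map and the kernel of the second both have torsion-free quotient. Hence they coincide on all of $C$.

It remains to check exactness under $\Gamma_*$. By the argument after Definition~\ref{type}, it can only fail when $a=b=0$, and then only in degree $0$. In that case $H^0(\V_{r,0})$ is spanned by $1$, which lifts to $\E$ by hypothesis. The pullback of this lift is a section of $F^*\E$ that maps to $1$.
\end{proof}

We turn to syzygies. For torsion-free sheaves $\G$ and $\G'$, write $\G\sy\G'$ if there is an exact sequence $0\to\Gamma_*(\G')\to G\to\Gamma_*(\G)\to0$ with $G$ a free $R$-module. We do not require $G$ to be minimal. This relation is compatible with twisting. Moreover,
\[
\G\sy\G'\quad\text{implies}\quad(\G')^\vee\sy\G^\vee\quad\text{and}\quad\G'\sy\G(-3).
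\]
The first implication holds because $R$ is Gorenstein. The second is Eisenbud's periodicity \cite{E}: in (\ref{periodic}), which is valid for any maximal Cohen-Macaulay module, take $G_0$ to be a lift of $G$.

\begin{lemma}\label{syz}
For every $r\ge1$,
\[
\begin{array}{llll}
\V_{r,2}\sy\V_{r+1,-2},&\V_{r+1,1}\sy\V_{r,-4},&\V_{1,1}\sy\V_{1,-3},&\V_{1,0}\sy\V_{1,-5},\\[3pt]
\W_{r,4}\sy\W_{r+1,-1},&\W_{r+1,2}\sy\W_{r,-2},&\W_{1,2}\sy\W_{1,-3},&\W_{1,0}\sy\W_{1,-4}.
\end{array}
\]
\end{lemma}

\begin{proof}
It suffices to prove the first and third relations of the top row. Up to twist, periodicity then gives the rest of that row, and duality gives the bottom row.

Put $\be_0=\be_{r+1}=0$. For $\ell\ge1$, a basis of $H^0(\cL_\ell)$ consists of the \emph{inner} monomials $\sigma^\alpha\tau^\beta\be_i$, with $\alpha,\beta\ge1$ and $\alpha+\beta=\ell$, together with the sections
\[
w_i=\tau^\ell\be_i+\sigma^\ell\be_{i+1},\qquad0\le i\le r.
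\]
We claim that $R_1\cdot H^0(\cL_\ell)=H^0(\cL_{\ell+3})$ for $\ell\ge2$. Multiplying inner monomials by $x$ and $y$ yields all inner monomials of degree $\ell+3$ with $\alpha,\beta\ge2$. Modulo these,
\[
xw_{i-1}\equiv\sigma^{\ell+2}\tau\be_i,\qquad yw_i\equiv\sigma\tau^{\ell+2}\be_i,\qquad zw_i\equiv\tau^{\ell+3}\be_i+\sigma^{\ell+3}\be_{i+1}.
\]
This proves the claim.

Consequently $\Gamma_*(\V_{r,2})$ is generated by the $2r+1$ elements $w_i=\tau^2\be_i+\sigma^2\be_{i+1}$ and $\sigma\tau\be_i$ of degree $0$. A relation $\sum_{i=0}^ru_iw_i+\sum_{i=1}^rv_i\sigma\tau\be_i=0$, with $u_i,v_i\in R_j$, means that
\[
\sigma^2u_{i-1}+\tau^2u_i+\sigma\tau v_i=0,\qquad 1\le i\le r .
\]
These equations give $u_{i-1}(1,0)=0$ and $u_i(0,1)=0$. An element of $R$ has the same value at the two points, so each of $u_0,\dots,u_r$ vanishes at both. Thus
\[
u_i=\sigma\tau g_i,\qquad v_i=\sigma^2g_{i-1}+\tau^2g_i
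\]
for binary forms $g_0,\dots,g_r$ of degree $3j-2$. Conversely, for any such forms these formulas solve the equations, and $u_i\in R$. The condition $v_i\in R$ says that $g_i(0,1)=g_{i-1}(1,0)$. So the relations of degree $j$ correspond to the sections $(g_r,\dots,g_0)$ of $\cL_{3j-2}$ on $X_{r+1}$. The correspondence is $R$-linear, which proves $\V_{r,2}\sy\V_{r+1,-2}$.

The products of $\sigma,\tau$ with $x,y,z$ span the binary quartics. By the claim, $\sigma$ and $\tau$ therefore generate $\Gamma_*(\V_{1,1})$. If $\sigma u+\tau v=0$ with $u,v\in R_j$, then as before $u$ and $v$ vanish at both points. So $(u,v)=(\sigma\tau^2g,\sigma^2\tau g)$, where $g$ is an arbitrary form of degree $3j-3$. This proves $\V_{1,1}\sy\V_{1,-3}$.
\end{proof}

\begin{definition}
For $m,j\ge0$, let $A_{m,j}$ and $B_{m,j}$ be the classes of vector bundles that have a twist $\E(i)$ of the following type:
\[
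A_{m,j}:\ (m+1;\,1,\,2+3j),\qquad
B_{m,j}:\ \begin{cases}(m;\,2,\,4+3j),&m\ge1,\\(1;\,0,\,3j),&m=0.\end{cases}
\]
\end{definition}

\begin{prop}\label{closed}
Let $m,j\geq 0$.
\begin{itemize}
\item[(1)] $F^*$ sends $A_{m,j}$ into $B_{m+1,2j}$ and $B_{0,j}$ into $B_{0,2j}$. For $m\ge1$ it sends $B_{m,j}$ into $A_{m-1,2j+1}$.
\item[(2)] If $\E$ lies in one of $A_{m,j}$ and $B_{m,j}$, then $\E\sy\E'$ for some $\E'$ in the other.
\item[(3)] If $\E$ lies in $A_{m,j}$ or $B_{m,j}$, then $8\Phi_\E(1/2)=4m+3+2j$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $\E$ itself has one of the listed types.

(1) Apply Lemma~\ref{frob}. For the last assertion, note that twisting by $\cO(-1)$ turns the type $(m;4,8+6j)$ into $(m;1,2+3(2j+1))$.

(2) Apply the horseshoe lemma to $\Gamma_*$ of (\ref{filt}), using one column of Lemma~\ref{syz} with its lower entry twisted by $\cO(j)$. We get $\E\sy\E'$, where $\Gamma_*(\E')$ is an extension of the two syzygy modules. The sheaf $\E'$ is locally free, being the kernel of a surjection of vector bundles. With $m\geq1$ in the first two lines, the four columns change the type as follows:
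\begin{align*}
(m;2,4+3j)&\sy(m+1;-2,-1+3j),\\
(m+1;1,2+3j)&\sy(m;-4,-2+3j),\\
(1;1,2+3j)&\sy(1;-3,-3+3j),\\
(1;0,3j)&\sy(1;-5,-4+3j).
\end{align*}
Twisting by $\cO(1)$, $\cO(2)$, $\cO(1)$, $\cO(2)$ respectively, we find that $\E'$ lies in $A_{m,j}$, $B_{m,j}$, $B_{0,j}$, $A_{0,j}$.

(3) By (2) and Proposition~\ref{modules}(2), it is enough to treat $A_{m,j}$. Let $\E$ have type $(r;a,b)$ with $a<b$ and $3\nmid ab$. The formulas for $h^0$ give
\[
H_\E=r(L_a+L_b)-\sum_{a+3i<0<b+3i}T^i,\qquad\text{where } L_\ell=\sum_{i\in\Z}\max\{\ell+3i,0\}\,T^i .
\]
If $\ell=3e+\delta$ with $\delta\in\{1,2\}$, then $L_\ell=T^{-e}\big(\delta/(1-T)+3T/(1-T)^2\big)$. Substitute $T=\exp(-h)$ and expand at $h=0$. The leading term of $L_\ell$ is $3h^{-2}$, and its constant term is
\[
\delta\Big(e+\frac12\Big)+3\Big(\frac{e^2}2-\frac1{12}\Big)=\frac{\ell^2}6+\frac1{12}.
\]
So $H_\E$ has leading term $6rh^{-2}$ and constant term
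\[
c_0(\E)=\frac{r(a^2+b^2+1)}6-\nu(a,b),
\]
where $\nu(a,b)$ is the number of multiples of $3$ between $a$ and $b$. By Lemma~\ref{frob}, the same formula holds for $F^*\E$ with $2a,2b$ in place of $a,b$. Since $(1+T)^3/(1+T^3)=4-3h^2+O(h^4)$, equation (\ref{mid}) gives
\[
8\Phi_\E(1/2)=c_0(F^*\E)-4c_0(\E)+\frac{9r}2=4r+4\nu(a,b)-\nu(2a,2b).
\]
For the type $(m+1;1,2+3j)$ this equals $4(m+1)+4j-(2j+1)=4m+3+2j$.
\end{proof}

\begin{theorem}\label{AB}
Put $\psi_m(t)=\varphi_m(t)$ for $m$ even and $\psi_m(t)=\varphi_m(1-t)$ for $m$ odd. Then
\[
\Phi_\E(t)=\begin{cases}\psi_m(t)+j\epsilon(t),&\text{if }\E\in A_{m,j},\\ \psi_m(1-t)+j\epsilon(t),&\text{if }\E\in B_{m,j}.\end{cases}
\]
\end{theorem}

\begin{proof}
In terms of the $\psi_m$, Definition~\ref{phim} reads
\begin{align*}
8\psi_m(t/2)&=\psi_{m+1}(1-t)+(4m+3)t,\\
8\psi_m(1-t/2)&=\psi_{m-1}(t)+\epsilon(t)+(4m+3)t\qquad(m\ge1),\\
8\psi_0(1-t/2)&=\psi_0(1-t)+3t .
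\end{align*}
We also have $8\epsilon(t/2)=2\epsilon(t)+2t$ and $\epsilon(1-t)=\epsilon(t)$.

We prove the theorem for $t\in\D\cap2^{-n}\Z$ by induction on $n$, for all $m$, $j$ and $\E$ at once. For $n=0$ both sides vanish. Suppose it holds for $n$, and let $t\in\D\cap2^{-n}\Z$. By (\ref{half}) and parts (1) and (3) of Proposition~\ref{closed},
\[
8\Phi_\E(t/2)=(4m+3+2j)t+
\begin{cases}
\psi_{m+1}(1-t)+2j\epsilon(t),&\E\in A_{m,j},\\
\psi_{m-1}(t)+(2j+1)\epsilon(t),&\E\in B_{m,j},\ m\ge1,\\
\psi_0(1-t)+2j\epsilon(t),&\E\in B_{m,j},\ m=0.
\end{cases}
\]
Comparison with the identities above gives the assertion at $t/2$. This covers the points of $2^{-n-1}\Z$ in $[0,1/2]$. The points in $[1/2,1]$ follow by reflection, using Proposition~\ref{closed}(2) and Proposition~\ref{modules}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cS$ be as in Lemma~\ref{start}. The module $\Gamma_*(\cS)$ is a second syzygy of $R/I$. By parts (1) and (2) of Proposition~\ref{modules}, the left side of the formula in the theorem is $\length(R/I)t+\Phi_\cS(t)$. Put $j=\lfloor d/3\rfloor$. By Lemma~\ref{start}, $\cS$ lies in $B_{0,j}$, $A_{0,j}$ or $B_{1,j}$ according as $d\equiv0$, $1$ or $2\bmod3$. Now apply Theorem~\ref{AB}.
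\end{proof}

\begin{example}
For $q=8$ and $c=1,\dots,8$, the colengths of $(x^8,y^8,z^8,f^c)$ are
\[145,\ 280,\ 375,\ 448,\ 483,\ 504,\ 511,\ 512.\]
\end{example}

\begin{remark}
The induction depends on the characteristic being $2$. In characteristic $p$, Frobenius pullback and reflection only give access to the intervals $[0,1/p]$ and $[1-1/p,1]$. We make no claim for odd $p$.
\end{remark}

\section{Some applications}\label{applications}

Let $g\in k[x_1,\dots,x_r]$ be as in the introduction, and put $\Theta=k[x_1,\dots,x_r]/(x_1^q,\dots,x_r^q)$. For $n\ge1$, let $\rho_n(g)$ be the number of Jordan blocks of odd size for multiplication by $g$ on $\Theta$. For a function $\psi$ on $\D$, put
\[
\Delta_n(\psi)=\sum_{i=0}^{q-1}(-1)^i\Big(\psi\Big(\frac{i+1}q\Big)-\psi\Big(\frac iq\Big)\Big).
\]
Then $\rho_n(g)=\sum_i(-1)^i\length(g^i\Theta/g^{i+1}\Theta)=q^r\Delta_n(\phi_g)$.

The passage from Conjecture~\ref{monsky} to the value of $\ehk(uv+f)$ is due to Monsky \cite{M2}, and the consequence for the $F$-signature was noted by Tucker \cite{Tu}. We include a derivation because the generating function that appears in it is needed again for Theorem~\ref{transcendental}.

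\begin{lemma}\label{uv}
Let $u,v$ be new variables. Then $e_n(uv+g)=2^{r+1}e_{n-1}(uv+g)+\rho_n(g)$ for $n\geq1$. Moreover,
\[
\ehk(uv+g)=1+\sum_{n\ge1}\frac{\rho_n(g)}{2^{(r+1)n}},\qquad s(uv+g)=2-\ehk(uv+g).
\]
\end{lemma}

\begin{proof}
On $k[u,v]/(u^q,v^q)$, multiplication by $uv$ has one block of size $q$ and two blocks of each size $i$ with $0<i<q$. Hence
\[
\frac{e_n(uv+g)}{q^{r+1}}=\frac1q\Big(1+2\sum_{0<i<q}\phi_g(i/q)\Big).
\]
Subtracting the same expression for $n-1$ leaves $\Delta_n(\phi_g)/q$. This gives the recursion. Since $e_0=1$, it also gives the formula for $\ehk$.

For a parameter ideal $J$ of a reduced $F$-finite Gorenstein local ring with maximal ideal $\mathfrak n$ and perfect residue field, the $F$-signature is the difference of the Hilbert-Kunz multiplicities of $J$ and $J:\mathfrak n$, see \cite{HL}. In our ring $J=(u+v,x_1,\dots,x_r)$ has colength $2$. So its Hilbert-Kunz multiplicity is $2$, and $J:\mathfrak n=\mathfrak n$.
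\end{proof}

\begin{prop}\label{gen}
The series $P(w)=\sum_{n\ge0}\rho_{n+1}(f)w^n$ is
\[
P(w)=\frac4{1-4w}+\frac{2(1-6w)}{(1-2w)(1-4w)}\sqrt{\frac{1+2w}{1-2w}}=6+20w+52w^2+136w^3+\cdots .
\]
\end{prop}

\begin{proof}
For a function $\psi$ on $\D$, put $P_\psi=\sum_{n\ge0}8^{n+1}\Delta_{n+1}(\psi)w^n$. Each $\Delta_n$ kills polynomials of degree at most one, and
\begin{equation}\label{split}
\Delta_{n+1}(\psi)=\Delta_n\Big(t\mapsto\psi\Big(\frac t2\Big)+\psi\Big(\frac{1+t}2\Big)\Big),\qquad n\ge1 .
\end{equation}
It follows that $P_\epsilon=4/(1-4w)$. Write $P_m$ for $P_{\varphi_m}$. Theorem~\ref{main} gives $P=P_0$, and Definition~\ref{phim} gives
\[
P_0=6+w(P_0+P_1),\qquad P_m=8m+6+w(P_{m-1}+P_{m+1}+P_\epsilon)\quad(m\ge1).
\]
This system has a unique solution in power series. The series $\gamma=(1-\sqrt{1-4w^2})/(2w)$ satisfies $\gamma=w(1+\gamma^2)$. So for any power series $U$, the equations with $m\ge1$ are solved by
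\[
P_m=\frac{8m+6+wP_\epsilon}{1-2w}+U\gamma^m .
\]
The equation for $P_0$ then becomes
\[
(1-w-w\gamma)U=w\Big(\frac8{1-2w}-P_\epsilon\Big)=\frac{4w(1-6w)}{(1-2w)(1-4w)}.
\]
Finally, $2w/(1-w-w\gamma)=\sqrt{(1+2w)/(1-2w)}-1$. Substituting the resulting $U$ into $P_0$ gives the formula.
\end{proof}

\begin{theorem}\label{irrational}
In characteristic $2$,
\[
\ehk(uv+x^3+y^3+xyz)=\frac43+\frac5{14\sqrt7},\qquad s(uv+x^3+y^3+xyz)=\frac23-\frac5{14\sqrt7}.
\]
The Hilbert-Kunz series $\sum_ne_n(uv+f)w^n$ equals $(1+wP(w))/(1-16w)$, which is algebraic but not rational. The function $\phi_f$ is not a $2$-fractal.
\end{theorem}

\begin{proof}
Lemma~\ref{uv} gives the series and shows that $\ehk(uv+f)=1+P(1/16)/16$. By Proposition~\ref{gen}, $P(1/16)=\frac{16}3+\frac{40}{7\sqrt7}$. If $\phi_f$ were a $2$-fractal, then by (\ref{split}) the numbers $\Delta_n(\phi_f)$ would satisfy a linear recurrence with constant coefficients. The series $P$ would then be rational, which it is not.
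\end{proof}

The results that \cite{M3,M4} derive from Conjecture~\ref{monsky} are now unconditional as well. In \cite{M4}, Monsky uses Hadamard products to write a certain transcendental number as a $\mathbb Q$-linear combination of Hilbert-Kunz multiplicities. We use the same device, together with a transcendence theorem for integrals of the third kind, to treat one specific hypersurface.

\begin{theorem}\label{transcendental}
The Hilbert-Kunz multiplicity of
\[
uv+x_1^3+y_1^3+x_1y_1z_1+x_2^3+y_2^3+x_2y_2z_2
\]
over $\mathbb F_2$ is $1+\sum_{n\ge1}\rho_n(f)^2/128^n=1.0726\ldots$. This number is transcendental, and so is the $F$-signature.
\end{theorem}

\begin{proof}
Consider the representation ring of Han and Monsky \cite{HM}. It has a basis $\delta_1,\delta_2,\dots$ given by the nilpotent Jordan blocks, and its product is the tensor product with the sum of the two operators. Put $\delta_0=0$ and $\mu_i=(-1)^i(\delta_{i+1}-\delta_i)$ for $i\geq0$. These elements form another basis. In characteristic $2$ one has $\mu_i\mu_j=\mu_l$, where $l$ is the sum of $i$ and $j$ in base $2$ without carries (see \cite{HM,M2}). So the linear map sending every $\mu_i$ to $1$ is a ring homomorphism. It sends $\delta_i$ to $1$ for $i$ odd and to $0$ for $i$ even. Therefore the number of odd blocks is multiplicative, and
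\[\rho_n\big(f(x_1,y_1,z_1)+f(x_2,y_2,z_2)\big)=\rho_n(f)^2.\]
The formula for the multiplicity now follows from Lemma~\ref{uv}.

Put $\theta=1/32$, and let
\begin{equation}\label{Q}
Q(\zeta)=\sum_{n\ge0}a_n\zeta^n=\frac{1-3\zeta}{(1-\zeta)(1-2\zeta)}\sqrt{\frac{1+\zeta}{1-\zeta}},\qquad|\zeta|<\frac12 .
\end{equation}
By Proposition~\ref{gen}, $\rho_{n+1}(f)=2^{n+1}(2^{n+1}+a_n)$. So the multiplicity is
\[
1+\theta\sum_{n\ge0}(2^{n+1}+a_n)^2\theta^n=1+\theta\Big(\frac4{1-4\theta}+4Q(2\theta)+\sum_{n\ge0}a_n^2\theta^n\Big).
\]
The first two terms in parentheses are algebraic. The third is transcendental by Theorem~\ref{period} below. The statement on the $F$-signature follows from Lemma~\ref{uv}.
\end{proof}

\section{An elliptic integral}\label{integral}

This section takes place in characteristic zero. We use the analytic subgroup theorem \cite{W} in the following form, see \cite[Chapter 6]{HW}.

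\begin{theorem}[W\"ustholz]\label{ast}
Let $J$ be a connected commutative algebraic group over $\Qb$ and $\mathfrak b$ a $\Qb$-subspace of $\Lie J$. Suppose $\mathbf u\in\mathfrak b\otimes\mathbb C$ and $\exp(\mathbf u)\in J(\Qb)$. Then $J$ has a connected algebraic subgroup $H$ over $\Qb$ such that $\Lie H\subseteq\mathfrak b$ and $\mathbf u\in\Lie H\otimes\mathbb C$.
\end{theorem}

The next lemma is a standard consequence (compare \cite{HW}).

\begin{lemma}\label{residues}
Let $Y$ be a smooth projective curve of genus one and $\xi$ a rational differential on $Y$, both defined over $\Qb$. Let $\gamma$ be a loop that avoids the poles of $\xi$ and has nonzero class in $H_1(Y(\mathbb C),\Z)$. If $\int_\gamma\xi=0$, then the residue divisor of $\xi$ is a $\Qb$-linear combination of principal divisors.
\end{lemma}

\begin{proof}
Let $J$ be the generalized Jacobian of $Y$ whose modulus is the polar divisor of $\xi$. It is an extension of the Jacobian of $Y$ by a connected linear group, and $\xi$ is the pullback of an invariant form $\omega$ on $J$, see \cite[Chapter V]{Se}. The image of $\gamma$ in $J$ determines a vector $\mathbf u\in\ker(\exp)$ with $\omega(\mathbf u)=\int_\gamma\xi=0$. Let $H$ be the subgroup given by Theorem~\ref{ast} for $\mathfrak b=\ker\omega$.

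The image of $\mathbf u$ in the Lie algebra of the Jacobian is nonzero, so $H$ maps onto the Jacobian. Hence $J/H$ is linear, and it is a product of copies of $\mathbb G_m$ and $\mathbb G_a$. The form $\omega$ comes from $J/H$. Thus $\xi=dh_0+\sum_i\beta_i\,dh_i/h_i$ with $\beta_i\in\Qb$ and $h_i\in\Qb(Y)$. Its residue divisor is $\sum_i\beta_i\operatorname{div}(h_i)$.
\end{proof}

\begin{theorem}\label{period}
Let $a_n$ be as in \eqref{Q} and $\theta=1/32$. Then $\beta=\sum_{n\ge0}a_n^2\theta^n$ is transcendental.
\end{theorem}

\begin{proof}
Let $Y$ be the smooth projective model of the curve
\[
\eta^2=\frac{(1+\zeta)(\zeta+\theta)}{(1-\zeta)(\zeta-\theta)}.
\]
It is a double cover of the $\zeta$-line branched at $\pm1$ and $\pm\theta$, so it has genus one. Termwise integration gives
\[
2\pi i\beta=\int_{|\zeta|=1/4}Q(\zeta)Q(\theta/\zeta)\frac{d\zeta}\zeta=\int_\gamma\xi,\qquad
\xi=\frac{(1-3\zeta)(\zeta-3\theta)\,\eta\,d\zeta}{(1-\zeta)(1-2\zeta)(\zeta-\theta)(\zeta-2\theta)}.
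\]
Here $\gamma$ is a lift of the circle to $Y$. The circle encloses exactly two branch points, so $\gamma$ is closed and has nonzero homology class.

We compute the residue divisor of $\xi$. The involutions $\iota_1(\zeta,\eta)=(\zeta,-\eta)$ and $\iota_2(\zeta,\eta)=(\theta/\zeta,\eta)$ commute, and each of them changes the sign of $\xi$. The poles of $\xi$ lie over $\zeta=1,\theta,1/2,2\theta$. Those over $1$ and $\theta$ are fixed by $\iota_1$, so their residues vanish. At the point $Z=(1/2,\sqrt{17/5})$ there is a simple pole, with residue $c\ne0$. The residue divisor is therefore $cD$, where
\[
D=[Z]-[\iota_1Z]-[\iota_2Z]+[\iota_1\iota_2Z].
\]
Choose a ramification point as the origin of $Y$, so that $\iota_1=-1$. The involution $\iota_2$ has fixed points, so it is of the form $X\mapsto X_0-X$. Since it commutes with $\iota_1$, we have $2X_0=0$. Hence the class of $D$ corresponds to the point $4Z$.

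Suppose $\beta$ is algebraic. Then Lemma~\ref{residues} applies to $\xi-\beta\,d\zeta/\zeta$, whose residue divisor is $cD-\beta\operatorname{div}(\zeta)$. It shows that the class of $D$ vanishes in $\Qb\otimes_\Z\operatorname{Pic}^0(Y)$. So $Z$ is a torsion point.

The four branch points remain distinct modulo $5$ and modulo $17$, so $Y$ has good reduction at these primes. Moreover $1/2\equiv\theta\bmod5$ and $1/2\equiv-\theta\bmod17$. Thus $Z$ reduces to a ramification point, and $2Z$ reduces to the origin, at the primes over both $5$ and $17$. A torsion point in the kernel of reduction has order a power of the residue characteristic. The order of $2Z$ is then a power of $5$ and a power of $17$, so $2Z=0$. But $Z$ is not a ramification point. This contradiction proves the theorem.
\end{proof}

\end{document}
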